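\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\title{Median Splittings of Surfaces and Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\proof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\diamond$ \bigskip}
\newcommand\runin[1]{\medskip\noindent{\bf #1}}
\newcommand\hyp{\mathbf{H}}
\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\Cuts{\mathcal{C}}
\newcommand\Maj{\operatorname{Maj}}
\newcommand\Prob{\operatorname{Prob}}
\newcommand\PSL{\operatorname{PSL}_2(\R)}
\newcommand\om{\omega}
\newcommand\Om{\Omega}
\newcommand\p{\partial}
\newcommand\tnu{\widetilde\nu}

\begin{document}

\maketitle

\section{Introduction}

Fix a closed orientable hyperbolic surface $S$, and regard $\Gamma=\pi_1(S)$ as a group of isometries of $\hyp^2$. A measured lamination on $S$ (equivalently, a measured foliation) has a dual $\R$-tree. The group $\Gamma$ acts on it with no proper invariant subtree, and no rank two free subgroup fixes an arc. Morgan-Otal \cite{MO} and Skora \cite{Sk} proved that these two properties characterize dual trees, and Farb-Wolf \cite{FW} gave a proof by harmonic maps. Guirardel \cite{Gu} later described the small actions of all one-ended hyperbolic groups on $\R$-trees, and Mart\'{\i}nez-Granado and Thurston \cite{MT} recently found further characterizations of dual trees. In all of these results the space acted on is a tree.

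Both sides of the correspondence belong to larger families. An $\R$-tree is a {\em median space} of rank one. Median spaces of finite rank include finite products of $\R$-trees, vertex sets of finite-dimensional CAT(0) cube complexes, and rescaled limits of these in a fixed dimension. A measured lamination is a {\em geodesic current}, that is, a locally finite $\Gamma$-invariant measure on the geodesics of $\hyp^2$, in whose support no two geodesics cross.

Every current $\mu$ has a dual median space. Share the mass of each geodesic equally between its two open half-planes. Call $p\in\hyp^2$ {\em generic} if the geodesics through $p$ form a null set, and let $v_p$ be the function $P\mapsto 1_P(p)$ on half-planes. The $L^1$ distance from $v_p$ to $v_q$ is the mass of the geodesics separating $p$ from $q$. We define $M_\mu$ to be the completion of the set obtained from the $v_p$ by repeatedly taking the majority vote of three functions.

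An isometric action on a median space is {\em small} if no rank two free subgroup preserves two convex sets at positive distance from each other. For a tree this is the usual condition on arc stabilizers. The action is {\em minimal} if there is no proper nonempty closed invariant subalgebra, where a subalgebra is a subset stable under medians. A {\em core} is a nonempty closed invariant subalgebra which lies in all the others.

\begin{theorem}
\label{theorem:surface}
Every small action of $\Gamma=\pi_1(S)$ on a complete median space of finite rank has a core, which is equivariantly isometric to $M_\mu$ for a unique geodesic current $\mu$. Conversely, the action on each $M_\mu$ is small and minimal, and the rank of $M_\mu$ is the supremum of the sizes of pairwise crossing families of geodesics in the support of $\mu$.
\end{theorem}

So for every $r$, the small minimal actions on complete median spaces of rank at most $r$ correspond bijectively to the currents with no $r+1$ pairwise crossing geodesics. The case $r=1$ is the theorem of Morgan-Otal and Skora (see \S\ref{section:trees}), which we do not assume.

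Since $M_\mu$ exists for every current, one would like to drop the hypothesis on the rank. This is impossible.

\begin{theorem}
\label{theorem:example}
There is a small, minimal action of $\Gamma$ on a complete median space which is not equivariantly isometric to any $M_\mu$.
\end{theorem}

The condition that works in every rank is amenability of the action on walls. Moreover, the surface is not needed. For a hyperbolic group we replace half-planes by {\em cuts}, which are open subsets of the boundary with at most two frontier points, and geodesic currents by {\em cut currents}. The definitions are in \S\ref{section:preliminaries}.

\begin{theorem}
\label{theorem:general}
Let a non-elementary hyperbolic group $G$ act by isometries on a complete median space $X$.
\begin{enumerate}
\item If the action is small and $X$ has finite rank, then $X$ has a core, which is equivariantly isometric to $M_\mu$ for a unique cut current $\mu$.
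\item If the action is minimal and the rank is arbitrary, then $X$ is equivariantly isometric to some $M_\mu$ if and only if its metric is given by an amenable wall system.
\end{enumerate}
Conversely, for every cut current $\mu$ the action on $M_\mu$ is small and minimal.
\end{theorem}

\begin{corollary}
\label{corollary:split}
Suppose that a one-ended hyperbolic group has a small action with no global fixed point on a complete median space of finite rank. Then it splits over a two-ended subgroup, or it acts properly and cocompactly on $\hyp^2$.
\end{corollary}

For $\R$-trees the corollary is part of the Rips theory \cite{BF}, and for cube complexes it is due to Beeker-Lazarovich \cite[Prop.~7.1]{BL}.

\subsection{Outline}

The proof uses the ergodic theory of the action on halfspaces.

\runin{Step 1 (Finite rank gives amenability):} Near any one halfspace of a finite rank median space, every other halfspace is nested with it. This gives real coordinates on the set of halfspaces in which the group acts by countably many translations. Together with smallness, it makes the action on halfspaces amenable.

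\runin{Step 2 (Walls have two ends):} Each halfspace divides an orbit into two parts. Amenability forces the interface to accumulate at no more than two points of $\p G$. So almost every halfspace either determines a cut or is trivial at infinity.

\runin{Step 3 (Medians at infinity):} Move three orbit points towards three typical points of $\p G$. Only a set of halfspaces of finite measure can ever affect their median, so the median converges.

\runin{Step 4 (Duality):} The limits do not depend on the orbit, so they generate a core. Their mutual distances are computed by the cuts of Step 2.

\subsection{Earlier work}

The link between median spaces and measured walls is due to Chatterji-Dru\c{t}u-Haglund \cite{CDH}. The pseudo-metric on $\hyp^2$ defined by a current was introduced in \cite{BIPP} and studied in \cite{DM}. The space in Theorem \ref{theorem:example} comes from the Liouville current, as in \cite{CD}. Fioravanti \cite{Fi2} proposed a different higher rank version of smallness; ours is necessary for duality, by the converse statements above.

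Step 1 plays the role of the slow growth of interval exchanges in Skora's argument. The local structure of halfspaces in finite rank was studied in \cite{Fi1}. We do not claim the idea of Step 2: it is a relative of the Benjamini-Schramm ``magic lemma'' in its hyperbolic form \cite{Hu}, and of results in \cite{BLS} and \cite{Bw}. The appendix proves the version that we need.

\section{Preliminaries}
\label{section:preliminaries}

\subsection{Median spaces}

In a metric space, let $I(x,y)$ be the set of $z$ with $d(x,z)+d(z,y)=d(x,y)$. The space is {\em median} if $I(x,y)\cap I(y,z)\cap I(z,x)$ is always a single point $m(x,y,z)$. The map $m$ is continuous, and isometric embeddings between median spaces preserve it.

A set is {\em convex} if it contains $I(x,y)$ whenever it contains $x$ and $y$. A {\em halfspace} is a nonempty convex set $h$ whose complement $h^*$ is nonempty and convex. Halfspaces $h,k$ are {\em transverse} if each of $h,h^*$ meets each of $k,k^*$. The {\em rank} is the supremum of the $n$ for which the median algebra $\{0,1\}^n$ embeds. It equals the supremum of the sizes of pairwise transverse families of halfspaces \cite[Prop.~6.2]{Bo2}.

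\subsection{Wall systems}

Let $G$ be a countable group. A {\em wall system} is a standard $\sigma$-finite measure space $(\Om,\nu)$ with
\begin{itemize}
\item a measure-preserving $G$-action, and a measure-preserving involution $\om\mapsto\om^*$ which commutes with it;
\item a measurable function $o:\Om\to\{0,1\}$ such that $o(\om^*)=1-o(\om)$ a.e.\ and $\nu\{go\ne o\}<\infty$ for all $g\in G$.
\end{itemize}
Here $G$ acts on functions by $(gx)(\om)=x(g^{-1}\om)$. Let $L(\Om)$ be the set of measurable $x:\Om\to\{0,1\}$, modulo null sets, with $x(\om^*)=1-x(\om)$ and $\nu\{x\ne o\}<\infty$. With the metric $d(x,y)=\nu\{x\neq y\}$ it is a complete separable median space on which $G$ acts by isometries. We say that the metric of a $G$-space $X$ is {\em given by} $\Om$ if $X$ embeds equivariantly and isometrically in $L(\Om)$.

The median of $L(\Om)$ is the pointwise majority vote $\Maj$. For odd $N$, the majority function of $N$ variables is a composition of majority functions of three variables \cite{Po}. Subalgebras are therefore stable under it.

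Let $G$ act on a countable median space $M$, and let $\Om_M\subset\{0,1\}^M$ be the Borel set of halfspaces. By \cite[Thm.~5.1]{CDH} there is an isometry-invariant measure on the pairs $\{h,h^*\}$ for which the pairs separating $x$ from $y$ have mass $d(x,y)$. Share this mass equally between $h$ and $h^*$, and identify $x\in M$ with the function $h\mapsto 1_h(x)$. Then $\Om_M$ is a wall system which gives the metric of $M$, and hence that of its completion.

For countable nonempty $A,B\subset L(\Om)$, let $\Om(A|B)$ be the set of $\om$ at which all members of $A$ take one value and all members of $B$ take the other.

\begin{lemma}
\label{lemma:hulls}
If a subalgebra $Y\subset L(\Om)$ contains $A$ and $B$, then the distance between their convex hulls in $Y$ is $\nu(\Om(A|B))$.
\end{lemma}

\proof The functions agreeing with the members of $A$ on $\Om(A|B)$ form a convex set, and likewise for $B$. This gives the lower bound. For the upper bound we may assume that $A=\{a_1,\dots,a_n\}$ and $B=\{b_1,\dots,b_l\}$ are finite, since $\Om(A|B)$ is a decreasing intersection of such sets of finite measure. Put $c_1=a_1$ and $c_k=m(c_{k-1},a_k,b_1)$. Then $c=c_n$ lies in the hull of $A$, and differs from $b_1$ exactly where all the $a_i$ do. In the same way we find $c'$ in the hull of $B$ which differs from $c$ exactly where all the $b_j$ do. Then $\{c\ne c'\}=\Om(A|B)$.
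\endproof

The hull of a countable set in a median space is the union of its hulls in countable subalgebras $M$. Applying the lemma in each $L(\Om_M)$, we see that the distance between the hulls of two countable sets can be computed in any subalgebra containing them. In particular, smallness passes to invariant subalgebras.

\subsection{Hyperbolic groups}

From now on $G$ is a non-elementary hyperbolic group, with the word metric of a finite symmetric generating set $\Sigma$. We write $(\cdot|\cdot)$ for the Gromov product at $1$. Besides elementary hyperbolic geometry \cite{GH}, we use the following facts.
\begin{enumerate}
\item[(H1)] A subgroup is finite, is two-ended, or contains a rank two free group. An infinite subgroup contains an element with north-south dynamics on $\p G$. A rank two free subgroup preserves no nonzero finite measure on $\p G$.
\item[(H2)] If $g_n\to\zeta\in\p G$, then along a subsequence $g_n\eta\to\zeta$ for all $\eta\in\p G$ with at most one exception.
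\item[(H3)] The Patterson-Sullivan probability measure $\lambda$ on $\p G$ is quasi-invariant, has full support and has no atoms. There are $C,\alpha>0$ such that, for each $y\in G$, the endpoints of the geodesic rays from $1$ through $y$ form a set of measure at most $Ce^{-\alpha|y|}$ \cite{Co}.
\item[(H4)] There are Borel maps $b_n:\p G\to\Prob(G)$ such that $\|b_n(g\zeta)-g\,b_n(\zeta)\|_1\to0$ for all $g$ and $\zeta$ (\cite{Ad}, \cite[Thm.~5.3.15]{BO}).
\end{enumerate}
For tuples of boundary points, ``almost every'' refers to powers of $\lambda$.

\subsection{Amenable wall systems}

A wall system is {\em amenable} if there are measurable maps $p_n:\Om\to\Prob(G)$ with $\|p_n(g\om)-g\,p_n(\om)\|_1\to0$ for all $g$ and a.e.\ $\om$. This is a standard form of Zimmer's amenability \cite{AR}. It can be checked separately on the pieces of a finite invariant partition. A countable Borel equivalence relation is {\em hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes.

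\begin{lemma}
\label{lemma:amenable}
\begin{enumerate}
\item $\Om$ is amenable if it maps equivariantly and measurably to the nonempty finite subsets of $\p G$. It is also amenable if its stabilizers are finite and its orbit relation is hyperfinite.
\item If $\Om$ is amenable and $K$ is a nonempty compact metrizable $G$-space, then $\Om\times K$ carries an invariant measure $\tnu$ which projects to $\nu$.
\item If $\Om$ is amenable, then the action on any invariant subalgebra of $L(\Om)$ is small.
\end{enumerate}
\end{lemma}

\proof (1) In the first case, average the maps of (H4) over the finite set. In the second, write the orbit relation as $\bigcup R_n$ and let $p_n(\om)$ be uniform on the finite set $\{\gamma:(\gamma^{-1}\om,\om)\in R_n\}$. Then $p_n(g\om)=g\,p_n(\om)$ as soon as $(g\om,\om)\in R_n$.

(2) Push $p_n(\om)$ to $K$ by an orbit map, and take a weak$^*$ limit point in the dual of $L^1(\Om;C(K))$. This is an equivariant family of probability measures on $K$, which we integrate against $\nu$.

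(3) Suppose that a rank two free group $F$ preserves convex sets at positive distance, containing $x$ and $y$ respectively. By Lemma \ref{lemma:hulls}, the $F$-invariant set $\Om(Fx|Fy)$ has finite positive measure. Part (2) with $K=\p G$ then gives a nonzero finite $F$-invariant measure on $\p G$, contrary to (H1).
\endproof

\subsection{Actions dual to a cut current}
\label{section:cuts}

A {\em cut} is a set $P\subset\p G$, other than $\emptyset$ and $\p G$, which is the interior of its closure and whose frontier has at most two points. Its opposite is the cut $P^*=\p G-\overline P$. The set $\Cuts$ of cuts gets its Borel structure from the space of closed subsets of $\p G$, by $P\mapsto\overline P$. For odd $N$ and $\eta\in(\p G)^N$ put
$$v_\eta(P)=\Maj\bigl(1_P(\eta_1),\dots,1_P(\eta_N)\bigr).$$
Then $gv_\eta=v_{g\eta}$. A {\em cut current} is a Borel measure $\mu$ on $\Cuts$, invariant under $G$ and under $P\mapsto P^*$, such that
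$$\mu\{v_\eta\ne v_{\eta'}\}<\infty\quad\mbox{for almost every pair of triples }\eta,\eta'.$$

Countably many of these sets cover $\Cuts$, since $P$ and $P^*$ are open and nonempty. So $\mu$ is $\sigma$-finite. By Fubini's theorem, almost every triple $\eta^0$ has distinct entries, misses the frontier of $\mu$-a.e.\ cut, and has $v_{\eta^0}$ at finite distance from almost every $v_\eta$. These conditions are $G$-invariant, so $o=v_{\eta^0}$ makes $(\Cuts,\mu)$ a wall system. Call its median space $L_\mu$. We define $M_\mu$ to be the smallest closed subalgebra of $L_\mu$ which contains $v_\eta$ for almost every triple $\eta$. It exists because $L_\mu$ is separable, and it is invariant because $\lambda$ is quasi-invariant. In \S\ref{section:surfaces} we check that for $G=\Gamma$ it is the space defined in the introduction.

The system $(\Cuts,\mu)$ is always amenable, by Lemma \ref{lemma:amenable}(1). Indeed, a cut with nonempty frontier determines a finite subset of $\p G$. The remaining cuts are open and closed. There are only countably many of them, and north-south dynamics shows that their stabilizers are finite.

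\section{Halfspaces in finite rank}

Throughout this section, $G$ acts on a countable median space $M$ of finite rank, and $\Om=\Om_M$.

\subsection{Local structure}

A {\em box} is a set $U=\{k\in\Om: A\cap k=\emptyset,\ B\subset k\}$, where $A,B\subset M$ are finite and nonempty. There are countably many boxes, and each has finite measure. Two members of a box are either nested or transverse. A halfspace which lies between two members of $U$ is again in $U$.

Let $Z_U$ be the set of $h\in U$ which are nested with every member of $U$. It is closed in $U$, and totally ordered by inclusion.

\begin{lemma}
\label{lemma:boxes}
Every halfspace lies in some $Z_U$.
\end{lemma}

\proof Extend the given halfspace $h$ to a maximal pairwise transverse family $h,k_1,\dots,k_n$, where $n\geq0$. Choose a finite subset of $M$ which meets $h$, $h^*$, and the four quadrants of each pair $h,k_i$. Let $U$ be the box of halfspaces which agree with $h$ on this set. Every member of $U$ is transverse to all the $k_i$. By maximality it is not transverse to $h$, so it is nested with $h$.
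\endproof

\subsection{Coordinates}

\begin{proposition}[Halfspaces move by translations]
\label{proposition:hyperfinite}
Off an invariant null set, the orbit relation of $G$ on $\Om$ is hyperfinite.
\end{proposition}

\proof For $h\in Z_U$ set $t_U(h)=\nu\{k\in U:k\subset h\}$. If $h\subset h'$ both lie in $Z_U$, then
\begin{equation}
\label{equation:length}
t_U(h')-t_U(h)=\nu\{k\in\Om: h\subsetneq k\subset h'\}.
\end{equation}
The right side is $G$-invariant and does not involve $U$. Hence, for any boxes $U,U'$ and any $g\in G$, the function $t_{U'}(gh)-t_U(h)$ is constant on $Z_U\cap g^{-1}Z_{U'}$. These constants generate a countable subgroup $\Lambda<\R$.

Next we make $t_U$ injective. Suppose that a fiber of $t_U$ contains $h\subsetneq h'$, and choose $x\in h'-h$. The value of $t_U$ on this fiber is $\sup\{t_U(k):k\in Z_U,\ x\notin k\}$. As $M$ is countable, only countably many fibers have more than one element. Each fiber is a chain of subsets of a countable set, so it has a countable subset which is both cofinal and coinitial. By (\ref{equation:length}) it is therefore null, apart from its least element if it has one. So after discarding an invariant null set, every $t_U$ is injective.

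List the boxes as $U_1,U_2,\dots$ and set $\tau(h)=(i,t_{U_i}(h))$, where $i$ is least with $h\in Z_{U_i}$. By Lemma \ref{lemma:boxes} this defines a Borel injection into $\Z\times\R$. It sends each $G$-orbit into a coset of $\Z\times\Lambda$. The orbit relation of a Borel action of a countable abelian group is hyperfinite \cite{GJ}. Pulling back its finite subrelations by $\tau$, and intersecting them with the orbit relation of $G$, proves the proposition.
\endproof

\begin{proposition}
\label{proposition:small}
If the action on $M$ is small, then $\Om$ is amenable.
\end{proposition}

\proof Let $F<G$ be free of rank two. An $F$-invariant halfspace which separates $x$ from $y$ lies in $\Om(Fx|Fy)$, and this set is null by Lemma \ref{lemma:hulls}. There are countably many choices of $F,x,y$. So by (H1), almost every stabilizer is finite or two-ended. A two-ended stabilizer determines its pair of limit points in $\p G$. Now apply Lemma \ref{lemma:amenable}(1) to each of the two parts of $\Om$, using Proposition \ref{proposition:hyperfinite} where the stabilizers are finite.
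\endproof

\section{Constructing medians at infinity}

In this section $(\Om,\nu)$ is any amenable wall system. Given $E\subset\Om$ of finite measure, put
$$W_\om=\{g\in G:g^{-1}\om\in E\}.$$
Then $W_{\gamma\om}=\gamma W_\om$ and $\nu\{\om:1\in W_\om\}<\infty$.

\subsection{Mass transport}
\label{section:transport}

Let $K$ be the set of maps $\pi:G\to G$ for which all the sequences $g,\pi(g),\pi^2(g),\dots$ are geodesic rays with one common endpoint $\xi(\pi)\in\p G$. It is compact in the product topology, and $G$ acts on it by conjugation. It is nonempty: take a limit of maps which move each vertex one step towards $z_n$, where $z_n$ tends to a boundary point.

Fix an invariant measure $\tnu$ on $\Om\times K$ as in Lemma \ref{lemma:amenable}(2). If $f\geq0$ is a measurable function on $\Om\times K\times G\times G$ which is invariant under the diagonal action, then invariance of $\tnu$ gives the {\em mass transport principle}
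\begin{equation}
\label{equation:mtp}
\int\sum_{y\in G}f(\om,\pi,1,y)\,d\tnu=\int\sum_{x\in G}f(\om,\pi,x,1)\,d\tnu.
\end{equation}

\begin{lemma}[Walls have two ends]
\label{lemma:ends}
For a.e.\ $\om$, the set $W_\om$ has at most two limit points in $\p G$.
\end{lemma}

The proof is in the appendix. The next lemma supplies the domination needed in Step 3.

\begin{lemma}[Few walls meet two rays]
\label{lemma:rays}
There is a conull set of points of $\p G$ with the following property. If $r,r'$ are geodesic rays from $1$ to two distinct points of this set, then
$$\nu\{\om: W_\om\mbox{ meets both }r\mbox{ and }r'\}<\infty.$$
\end{lemma}

\proof For $\eta\in\p G$ and a positive integer $T$, let $B(\eta,T)$ be the set of $(\om,\pi)$ such that $(\xi(\pi)|\eta)\le T$ and $W_\om$ meets some geodesic ray from $1$ to $\eta$. Suppose that $(\om,\pi)\in B(\eta,T)$, and that $y\in W_\om$ lies on such a ray. Then $(y|\xi(\pi))$ exceeds $T$ by at most a hyperbolicity constant. So the ray $\pi^*y=\{y,\pi(y),\dots\}$ passes within a distance $T'$ of $1$, where $T'$ depends only on $T$.

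Use (H3), and then (\ref{equation:mtp}):
\begin{align*}
\int\tnu(B(\eta,T))\,d\lambda(\eta)
&\le C\int\sum_{y\in W_\om,\ d(1,\pi^*y)\le T'}e^{-\alpha|y|}\,d\tnu\\
&=C\int_{\{1\in W_\om\}}\ \sum_{x:\ d(x,\pi^*1)\le T'}e^{-\alpha|x|}\,d\tnu.
\end{align*}
The $T'$-neighborhood of a geodesic ray from $1$ contains a bounded number of elements of each length. So the last sum is uniformly bounded, and the integral is finite. Thus for almost every $\eta$ we have $\tnu(B(\eta,T))<\infty$ for all $T$.

Let $\eta\ne\eta'$ be two such points. For large $T$, no $\xi\in\p G$ has both $(\xi|\eta)>T$ and $(\xi|\eta')>T$. So the product of the set in the lemma with $K$ lies in $B(\eta,T)\cup B(\eta',T)$.
\endproof

\subsection{Boundary values}

\begin{proposition}
\label{proposition:values}
There is a measurable equivariant map $\om\mapsto P_\om$, defined a.e., where $P_\om$ is a cut, $\emptyset$ or $\p G$ and $P_{\om^*}=P_\om^*$, with the following properties.
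\begin{enumerate}
\item Let $x\in L(\Om)$. For a.e.\ $\om$, and for all but at most two $\zeta\in\p G$, we have $(gx)(\om)\to1_{P_\om}(\zeta)$ as $g\to\zeta$.
\item Let $Y\subset L(\Om)$ be a nonempty closed invariant subalgebra, and let $N\geq3$ be odd. For almost every $\eta\in(\p G)^N$, the function $\om\mapsto v_\eta(P_\om)$ belongs to $Y$.
\end{enumerate}
\end{proposition}

\proof Given $x\in L(\Om)$, define $W_\om$ using the set
$$E=\{x\ne o\}\cup\bigcup_{s\in\Sigma}\{so\ne o\}.$$
If $g\notin W_\om$, then $(gx)(\om)=(go)(\om)=(gso)(\om)$ for all $s\in\Sigma$. So $(gx)(\om)$ equals $(go)(\om)$, and is constant, along any path in the Cayley graph which misses $W_\om$.

If $\zeta$ is not a limit point of $W_\om$, then any two vertices close enough to $\zeta$ are joined by a geodesic missing $W_\om$. Hence $(gx)(\om)$ and $(go)(\om)$ take one constant value for $g$ near $\zeta$. This value is locally constant in $\zeta$, and by Lemma \ref{lemma:ends} it is defined off at most two points. Let $P_\om$ be the interior of the closure of the set of $\zeta$ at which $(go)(\om)\to1$. This definition is equivariant, commutes with $*$, and does not involve $x$. The frontier of $P_\om$ lies in the limit set of $W_\om$, and (1) holds.

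For (2), take $x\in Y$. For almost every $\eta$, the points $\eta_i$ are distinct and lie in the conull set of Lemma \ref{lemma:rays}. Since $\lambda$ has no atoms, Fubini's theorem lets us assume also that for a.e.\ $\om$ no $\eta_i$ is a limit point of $W_\om$. Choose geodesic rays $r_i$ from $1$ to $\eta_i$, and put
$$x_n=\Maj\bigl(r_1(n)x,\dots,r_N(n)x\bigr)\in Y.$$
Then $x_n(\om)\to v_\eta(P_\om)$ for a.e.\ $\om$. If $W_\om$ meets at most one of the rays, then at least $N-1$ of the votes equal $o(\om)$, so $x_n(\om)=o(\om)$ for every $n$. By Lemma \ref{lemma:rays} the remaining $\om$ form a set of finite measure. By dominated convergence, $x_n$ converges in $L(\Om)$, and the limit lies in $Y$.
\endproof

\section{Proving that the core is dual to a current}

\subsection{Hyperbolic groups}

\begin{proposition}
\label{proposition:core}
\begin{enumerate}
\item If $\Om$ is amenable, then $L(\Om)$ has a core, and the core is equivariantly isometric to $M_\mu$ for some cut current $\mu$.
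\item For every cut current $\mu$, the core of $L_\mu$ is $M_\mu$. The action on $M_\mu$ is small and minimal, and it determines $\mu$.
\end{enumerate}
\end{proposition}

\proof (1) Restrict $\nu$ to the set where $P_\om$ is a cut, and let $\mu$ be its image under $\om\mapsto P_\om$. By Proposition \ref{proposition:values}(2), $\mu$ is a cut current. Extend each $x\in L_\mu$ by $x(\emptyset)=0$ and $x(\p G)=1$. Then $x\mapsto x(P_\om)$ is an equivariant isometric embedding $L_\mu\to L(\Om)$. The image of $M_\mu$ is a closed invariant subalgebra. The preimage of any nonempty closed invariant subalgebra is a closed subalgebra containing almost every $v_\eta$, so it contains $M_\mu$.

(2) Apply the construction to the amenable system $(\Cuts,\mu)$. Suppose that $g\to\zeta$ and that $\zeta$ is not in the frontier of $P$. By (H2), at least two entries of $g\eta^0$ are close to $\zeta$, so $(go)(P)=v_{g\eta^0}(P)\to1_P(\zeta)$. Thus the cut associated to $P$ is $P$ itself, and by the proof of (1) the core of $L_\mu$ is $M_\mu$. A core is minimal, and smallness is Lemma \ref{lemma:amenable}(3).

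To recover $\mu$, fix any $x\in M_\mu$ and let $\Phi(P)\in\{0,1\}^G$ be the function $g\mapsto(gx)(P)$. By Proposition \ref{proposition:values}(1), for a.e.\ $P$ this function is nonconstant and its limits at $\p G$ determine $P$. So $\Phi_*\mu$ determines $\mu$. Let $A,B\subset G$ be finite and nonempty. By Lemma \ref{lemma:hulls} and the symmetry of $\mu$, the $\Phi_*\mu$-measure of the functions equal to $0$ on $A$ and to $1$ on $B$ is half the distance between the hulls of $Ax$ and $Bx$ in $M_\mu$. These finite numbers determine $\Phi_*\mu$.
\endproof

\noindent
{\bf Proof of Theorem \ref{theorem:general}: }
The last sentence, and the uniqueness of $\mu$, are Proposition \ref{proposition:core}(2).

For (2), the metric of $M_\mu$ is given by the amenable system $(\Cuts,\mu)$. Conversely, suppose that $X$ embeds in $L(\Om)$ with $\Om$ amenable. Its image is a closed invariant subalgebra, so it contains the core. By minimality it equals the core.

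For (1), let $M\subset X$ be the subalgebra generated by an orbit. It is countable, has finite rank, and the action on it is small. By Proposition \ref{proposition:small}, the metric of $\overline M$ is given by an amenable system. So $\overline M$ has a core $Y_0\cong M_\mu$. Let $Y\subset X$ be any nonempty closed invariant subalgebra, and let $M'$ be generated by $M$ and an orbit in $Y$. In the same way $\overline{M'}$ has a core. This core lies in $Y_0$, hence equals $Y_0$, and it also lies in $Y\cap\overline{M'}$. Thus $Y_0$ is a core of $X$.
\endproof

\noindent
{\bf Proof of Corollary \ref{corollary:split}: }
The core is not a point, so $\mu\neq0$ and a cut exists. The boundary of a one-ended hyperbolic group is connected and has no global cut point \cite{Sw}. So the frontier of the cut is a separating pair, and $\p G$ has a local cut point. By \cite[Thm.~6.2]{Bo1}, a one-ended hyperbolic group whose boundary has a local cut point splits over a two-ended subgroup or acts properly and cocompactly on $\hyp^2$.
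\endproof

\subsection{Surfaces}
\label{section:surfaces}

Now let $G=\Gamma$. A cut of the circle $\p\Gamma$ is an open arc with two distinct endpoints, and we identify it with the corresponding half-plane. Theorem \ref{theorem:surface} follows from Theorem \ref{theorem:general} and the three verifications below.

\runin{Cut currents are geodesic currents.} Let $\mu$ be a cut current, and let $I,J$ be disjoint closed arcs. Choose triples $\eta,\eta'$, one in each complementary arc, with $\mu\{v_\eta\ne v_{\eta'}\}<\infty$. This set contains both half-planes of every geodesic from $I$ to $J$. So $\mu$ is locally finite.

Conversely, let $\mu$ be a geodesic current. Almost every $p\in\hyp^2$ is generic, by Fubini's theorem. Fix such a point and a triple $\eta$ of distinct points. A half-plane far from $p$ subtends a small angle at $p$, so its closure contains at most one $\eta_i$. Hence $v_\eta$ and $v_p$ differ only on half-planes whose boundaries meet a fixed ball, and these have finite measure. So $\mu$ is a cut current and $v_p\in L_\mu$.

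\runin{The two definitions of $M_\mu$ agree.} Use the definition in \S\ref{section:cuts}. Fix a generic $p$ and $\epsilon>0$. The half-planes containing the ball $B(p,\epsilon)$ subtend angles at $p$ which exceed a straight angle by a definite amount. Take $N$ large and odd, and $\eta\in(\p\Gamma)^N$ close to a tuple which is equally spaced as seen from $p$. Then $v_\eta(P)=v_p(P)$ unless the boundary of $P$ meets $B(p,\epsilon)$. By Proposition \ref{proposition:values}(2) we can choose $\eta$ so that $v_\eta\in M_\mu$. Letting $\epsilon\to0$ gives $v_p\in M_\mu$. The closed subalgebra generated by the $v_p$ is invariant, so by minimality it is all of $M_\mu$.

\runin{The rank.} Suppose that $n$ geodesics of the support cross pairwise. Choose a finite set $A$ of generic points off these geodesics, meeting both sides of each and all four quadrants of each pair. The half-planes close to a given side of the $i$th geodesic form a set of positive measure, on which each $v_p$ with $p\in A$ is constant. Evaluation on this set defines a halfspace of the finite subalgebra generated by these $v_p$. The resulting $n$ halfspaces are pairwise transverse, so the rank is at least $n$.

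For the converse, note that every $x\in M_\mu$ satisfies $x(P)x(P')=0$ for $\mu\times\mu$-a.e.\ pair of disjoint half-planes. Indeed, this holds for the $v_p$, and it survives medians and limits. Suppose that $\{0,1\}^n$ embeds in $M_\mu$. For a.e.\ $P$, evaluation at $P$ is a median-preserving map $\{0,1\}^n\to\{0,1\}$, so it is constant, a coordinate, or the complement of a coordinate. Let $U_i$ be the set where it is the $i$th coordinate. Then $\mu(U_i)>0$, since the edges of the cube have positive length. For a.e.\ $(P_1,\dots,P_n)\in\prod U_i$ and all $i\ne j$, each of $P_i,P_i^*$ must meet each of $P_j,P_j^*$, because some vertex of the cube takes the value $1$ on both. The boundaries of such $P_i$ are pairwise crossing geodesics, and almost surely lie in the support.
\endproof

\subsection{The case of trees}
\label{section:trees}

Let $\Gamma$ act on an $\R$-tree $T$, not a point, with no proper invariant subtree and no rank two free subgroup fixing an arc. The completion $\overline T$ is a median space of rank one. The action on it is small, since a group preserving two subtrees at positive distance fixes the bridge between them, and this bridge contains an arc of $T$.

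By Theorem \ref{theorem:surface}, the core of $\overline T$ is $M_\mu$ for a measured lamination $\mu$, which is nonzero because $\Gamma$ fixes no point. The dual tree $T_\mu$ of the lamination \cite{MS} is spanned by the points $v_p$, so it embeds equivariantly and isometrically in $\overline T$. Both $T$ and $T_\mu$ are minimal invariant subtrees of $\overline T$, and so they coincide. This recovers the theorem of Morgan-Otal and Skora.

\section{An example of infinite rank}

We prove Theorem \ref{theorem:example}. Let $X$ be the dual space of the Liouville current. Every point of $\hyp^2$ is generic, and $d(v_p,v_q)$ is a constant multiple of the hyperbolic distance. So $\PSL$ acts on $X$ by isometries. Its orbit maps are continuous, since this is true at the generating points $v_p$.

Let $a_1,b_1,\dots,a_g,b_g$ be standard generators of $\Gamma$, and write $a=a_1$, $b=b_1$. The axes of $a$ and $b$ cross. Consider the representations $\rho:\Gamma\to\PSL$ for which $\rho(a)$ and $\rho(b)$ are elliptic and $\rho(ab)$ is hyperbolic. They form an open set. It is nonempty: send $a_1,b_2$ to a half-turn, send $b_1,a_2$ to a half-turn about another point, and kill the other generators. Faithful representations are dense in $\operatorname{Hom}(\Gamma,\PSL)$ \cite[Thm.~1]{DK}, so we may choose a faithful $\rho$ in this set. Let $\Gamma$ act on $X$ through $\rho$.

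\runin{The action is minimal.} The elliptic element $\rho(a)$ has infinite order. So the closure of $\rho(\Gamma)$ properly contains a rotation group, which is a maximal subgroup of $\PSL$. Thus $\rho(\Gamma)$ is dense. A closed $\rho(\Gamma)$-invariant subalgebra is therefore invariant under $\PSL$, and in particular under the Fuchsian action of $\Gamma$. That action is minimal by Theorem \ref{theorem:surface}.

\runin{The action is small.} Otherwise, by Lemma \ref{lemma:hulls}, some rank two free group $\rho(F)$ preserves a set of half-planes of finite positive Liouville measure. Sending each arc to its initial endpoint gives a nonzero finite $\rho(F)$-invariant measure on the circle with no atoms. An unbounded sequence in $\PSL$ has a subsequence which converges to a constant off one point, so it cannot preserve such a measure. Hence $\rho(F)$ is relatively compact, and so abelian, a contradiction.

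\runin{The action is not dual to a current.} The stable length $\ell(\gamma)=\lim d(x,\gamma^nx)/n$ does not depend on $x$. Taking $x=v_p$, we find that on $X$
$$\ell(a)=\ell(b)=0<\ell(ab).$$
On a dual space $M_\mu$, the same choice of $x$ shows that $\ell(\gamma)$ is the intersection number $i(\mu,\gamma)$. Since the axes of $a$ and $b$ cross, $ab$ is obtained by smoothing a crossing of the two curves, and so $i(\mu,ab)\le i(\mu,a)+i(\mu,b)$ (see \cite{MT}). Hence no $M_\mu$ embeds equivariantly and isometrically in $X$.
\endproof

\section{Appendix}

Here we prove Lemma \ref{lemma:ends}. We work on $(\Om\times K,\tnu)$ as in \S\ref{section:transport}, and write $W=W_\om$ and $\xi=\xi(\pi)$. By invariance, a statement which holds almost everywhere at the vertex $1$ holds almost everywhere at all vertices.

Call $\pi(g)$ the {\em parent} of $g$, and count a vertex among its own ancestors and descendants. Call a vertex {\em heavy} if infinitely many of its descendants lie in $W$. The parent of a heavy vertex is heavy. A heavy vertex has a heavy child, since it has only finitely many children.

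\runin{The heavy vertices form lines.} If $w\in W$ has a heavy ancestor, let $q(w)$ be the first one. Let $Q$ be the image of $q$. Sending unit mass from $w$ to $q(w)$ and using (\ref{equation:mtp}) gives
$$\tnu\{1\in Q\}\le\tnu\{1\in W\}<\infty.$$
Every heavy vertex has a descendant in $Q$. For $y\in Q$, let $s(y)$ be the first proper ancestor of $y$ in $Q$, if there is one. Each $z\in Q$ has a heavy child, and therefore has at least one $s$-preimage. On the other hand, (\ref{equation:mtp}) gives
$$\int_{\{1\in Q\}}|s^{-1}(1)|\,d\tnu=\tnu\{1\in Q,\ s(1)\mbox{ is defined}\}\le\tnu\{1\in Q\}.$$
So almost everywhere $s$ is a bijection of $Q$.

Let $x$ be heavy. Iterating $s$ from a descendant of $x$ in $Q$ shows that $x$ has an ancestor in $Q$. Let $z$ be the first one. Two heavy children of $x$ would yield two $s$-preimages of $z$, so $x$ has exactly one heavy child. The heavy vertices therefore form disjoint bi-infinite geodesics ending at $\xi$. There are only finitely many of these, since any finite number of geodesics ending at $\xi$ meet a common ball whose radius depends only on $G$. Let $Z$ be the finite set consisting of $\xi$ and their other endpoints.

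\runin{The limit set of $W$ lies in $Z$.} Let $w_n\in W$ converge to $\zeta\ne\xi$. The rays from the $w_n$ to $\xi$ all meet a fixed ball. By a diagonal argument we may pass to a subsequence and find vertices $x_0,x_1,\dots$, each a child of the one before, and each an ancestor of all but finitely many $w_n$. These vertices are heavy. They form a ray which is a limit of geodesics from $x_0$ to $w_n$, and so it ends at $\zeta$. Thus $\zeta\in Z$.

\runin{The set $Z$ has at most two points.} Suppose that $|Z|\geq3$ on a set of positive measure, and restrict to this invariant set. There $Q$ is infinite. For $x\in G$, let $\varphi(x)$ be the greatest distance from $x$ to a geodesic line joining two points of $Z$. Since $|Z|\geq3$, this integer-valued function is proper. So its restriction to $Q$ attains its minimum on a finite nonempty set $Q_0$, which depends equivariantly on $(\om,\pi)$.

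Let each point of $Q$ spread unit mass evenly over $Q_0$. The left side of (\ref{equation:mtp}) is then at most $\tnu\{1\in Q\}<\infty$. The right side is infinite, because $\tnu\{1\in Q_0\}>0$ and each point of $Q_0$ receives infinite mass. This contradiction proves the lemma.
\endproof

\end{document}
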